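\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\widehat{\mathbb L}}
\newcommand{\Rh}{\widehat R}

\title[Undecidability with infinite cyclic fundamental group]
{Formality and homeomorphism are undecidable for manifolds with infinite cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(\pi\) be a finitely presented group and let \(N\ge65\).
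We prove that formality of closed oriented \(N\)-manifolds with
fundamental group \(\pi\) is algorithmically undecidable if and only if
\(\pi\) is \(1\)-formal and \(b_1(\pi)>0\).
Thus, already for \(\pi=\Z\) and a fixed rational cohomology algebra,
no finite list of computable tensors extending the Bianchi-Massey and
pentagonal tensors characterizes formality.
The same construction shows that homotopy equivalence, homeomorphism and
diffeomorphism are undecidable for closed \(N\)-manifolds with
fundamental group \(\Z\), or with any fixed finitely presented
fundamental group containing an element of infinite order.
For these groups this settles a problem raised by Nabutovsky and
Weinberger, who proved decidability in the simply connected case.
The method realizes linear boundary value problems by finite complexes.
Power series solutions govern formality, and Laurent polynomial
solutions govern the homotopy type.
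\end{abstract}
\maketitle

\section{Introduction}

Formality of a space means that, up to weak equivalence, its cohomology
ring can replace its commutative differential graded algebra (CDGA) of
rational polynomial forms \cite{Sullivan}.
For several classes of closed manifolds it is detected by one or two
tensors on the cohomology. Let \(n\ge2\). The Bianchi-Massey tensor
\(\mathcal F\) of Crowley and Nordstr\"om suffices for
\((n-1)\)-connected manifolds up to dimension \(5n-3\) \cite{CN}.
Zhou showed that it suffices for orientable sphere bundles over formal
manifolds \cite{Zhou}. Nagy and Nordstr\"om reached dimension \(5n-2\)
by adding the pentagonal tensor \(\mathcal P\) \cite{NN}.

In general, formality amounts to the successive vanishing of Harrison
classes \(\kappa_3,\kappa_4,\ldots\), represented by the operations
\(m_r\) of a minimal \(C_\infty\)-model \cite{Kadeishvili}.
Fiorenza and L\^e compared \(\kappa_3\) with \(\mathcal F\) \cite{FL}.
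Yang and Liu obtained the next comparison, with no restriction on the
fundamental group \cite[Theorem 1.3]{YL}.

\begin{theorem}[Yang, Liu]\label{thm:YL}
For a closed connected oriented manifold \(M\) of dimension at least
two with \(\mathcal F_M=0\), the tensor \(\mathcal P_M\) is zero exactly
when \(\kappa_4(M)\) is zero.
\end{theorem}

They deduce that two tensors detect formality for certain two-stage
sphere bundles, and they propose constructing tensors in all higher
arities. Such tensors give a test for formality once one knows at which
arity to stop. If \(b_1(M)=0\), the dimension provides a bound.
We show that otherwise there is, in general, no test of any kind.

In the decision problems below, the input is a triangulation of a closed
connected oriented smooth manifold, which is promised to have the stated
dimension and fundamental group. A finitely presented group is
\emph{\(1\)-formal} if its Malcev Lie algebra is the completion of a
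quadratic Lie algebra. Examples are free groups, free abelian groups and
the fundamental groups of all formal spaces \cite{Sullivan}.
Our main result is the following.

\begin{theorem}\label{thm:main}
Let \(\pi\) be a finitely presented group and let \(N\ge65\).
The following are equivalent:
\begin{enumerate}
\item no algorithm decides formality of closed \(N\)-manifolds with
fundamental group \(\pi\);
\item \(\pi\) is \(1\)-formal and \(b_1(\pi)>0\);
\item for every recursively enumerable set \(S\subseteq\N\) there is a
computable sequence of closed \(N\)-manifolds \(M_j\), with fundamental
group \(\pi\) and isomorphic rational cohomology algebras, such that
\(M_j\) is formal if and only if \(j\notin S\).
\end{enumerate}
\end{theorem}

The first application concerns the range of obstructions.

\begin{theorem}\label{thm:range}
For each \(N\ge65\) there is a Poincar\'e duality algebra \(H\) such
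that the following hold for closed \(N\)-manifolds \(M\) with
\(\pi_1(M)\cong\Z\) and \(H^*(M;\Q)\cong H\).
\begin{enumerate}
\item For every \(r\), formality is undecidable among those with
\(\kappa_3=\cdots=\kappa_r=0\). In particular, it is undecidable among
those with \(\mathcal F_M=0\) and \(\mathcal P_M=0\).
\item For nonformal \(M\), the arity of the first nonzero obstruction is
not bounded by any computable function of the number of simplices.
\end{enumerate}
\end{theorem}

The second application concerns the classification of manifolds.
Markov derived the unsolvability of the homeomorphism problem from
unsolvable problems about groups \cite{Markov}. Nabutovsky and
Weinberger proved that the problem is solvable for simply connected
manifolds of dimension at least five \cite[Theorem 1]{NW}. They also
showed that it is unsolvable for certain fixed fundamental groups, with
unsolvable word problem or noncomputable homology. In the footnote
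preceding their Theorem 2 they ask how the homotopy classification
depends algorithmically on the fundamental group, and they single out
free abelian groups. We prove undecidability already for \(\Z\).

\begin{theorem}\label{thm:homeo}
Let \(\pi\) be a finitely presented group with an element of infinite
order, let \(N\ge65\), and let \(S\subseteq\N\) be recursively
enumerable. There are a closed \(N\)-manifold \(M_*\) and a computable
sequence of closed \(N\)-manifolds \(M_j\), all with fundamental group
\(\pi\), such that:
\begin{enumerate}
\item if \(j\in S\), then \(M_j\) is diffeomorphic to \(M_*\);
\item if \(j\notin S\), then \(M_j\) is not homotopy equivalent to
\(M_*\).
\end{enumerate}
Hence homotopy equivalence, homeomorphism and diffeomorphism are
undecidable for closed \(N\)-manifolds with fundamental group \(\pi\).
For \(\pi=\Z\), all these manifolds can be chosen formal, with
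isomorphic rational cohomology algebras.
\end{theorem}

The three theorems come from one construction. We consider systems
\(\Sigma(g)\) of first-order linear partial differential equations with
constant coefficients in variables \(x_1,\ldots,x_m\). Their boundary
data \(g\) are Laurent polynomials in \(t_k=e^{x_k}\). To such a system
we attach a finite complex \(X(g)\) with fundamental group \(\Z\), and
we prove
\[
\begin{aligned}
X(g)\text{ is formal}
 &\iff \Sigma(g)\text{ is solvable in }\Q[[x_1,\ldots,x_m]],\\
X(g)\simeq X(0)
 &\iff \Sigma(g)\text{ is solvable in }\Z[t_1^{\pm1},\ldots,t_m^{\pm1}].
\end{aligned}
\]
One loop supplies all \(m\) variables, because it can act separately on
each entry of an iterated Whitehead product. The main point is to
express differentiation and restriction by relations which are finite
over the group ring and which become quadratic after completion.

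The undecidability comes from Hilbert's tenth problem. The idea of
encoding it in power series through the operators \(x_k\partial_k\) is
taken from Denef and Lipshitz \cite{DL}. Factorial polynomials are used
for a similar purpose by Abramov and Petkov\v sek \cite{AP}.
Hilbert's tenth problem was applied to loop space homology by Anick
\cite{Anick}, and to the extension problem, through Whitehead products,
by \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'inek and Wagner
\cite{CKMVW}. Those results concern simply connected spaces, for which
formality and homotopy equivalence are decidable.

Section \ref{sec:prelim} collects facts on Lie models and thickenings.
Section \ref{sec:systems} constructs two undecidable boundary systems.
Section \ref{sec:forward} defines \(X(g)\) and turns solutions into
equivalences. Section \ref{sec:converse} recovers solutions from
equivalences. Section \ref{sec:applications} proves Theorems
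\ref{thm:main}, \ref{thm:range} and \ref{thm:homeo}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lie models and Harrison obstructions}

Cohomology has rational coefficients, and \(0\in\N\).
Let \(E\) be a finite-dimensional rational vector space, graded in
nonnegative degrees. Write \(\LL(E)\) for the free graded Lie algebra on
\(E\), completed in each degree with respect to bracket length. We call
bracket length \emph{weight}. Maps between complete Lie algebras are
continuous, and ideals are closed. An \emph{isotopy} is an automorphism
of \(\LL(E)\) which is the identity modulo brackets.

The dual of the commutative bar construction identifies
\(C_\infty\)-structures on \((sE)^\vee\) with differentials
\(d=d_1+d_2+\cdots\) of degree \(-1\) on \(\LL(E)\). The component
\(d_r\) of \emph{arity} \(r\) sends \(E\) to weight \(r\) and is the
transpose of \(m_r\). We call \((\LL(E),d)\) a \emph{Lie model} of a
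finite connected complex \(X\) if this \(C_\infty\)-algebra, with a unit
adjoined, is quasi-isomorphic to \(A_{PL}(X)\). The components \(d_1\)
and \(d_2\) then determine the algebra \(H^*(X)\).

A Lie model is \emph{minimal} if \(d_1=0\). A minimal model exists and,
once \((sE)^\vee\) is identified with \(H^{>0}(X)\), it is unique up to
isotopy. The space \(X\) is formal if and only if an isotopy conjugates
\(d\) to \(d_2\). See \cite{Kadeishvili} and
\cite[Sections 10.3, 10.4 and 11.4]{LV}.

Suppose that a minimal model has \(d=d_2+d_r+d_{r+1}+\cdots\), where
\(r\ge3\). The obstruction \(\kappa_r(X)\) is the class of \(d_r\)
modulo the commutators \([\zeta,d_2]\), where \(\zeta\) is a derivation
of degree zero and arity \(r-1\). If it vanishes, conjugation by a
suitable \(e^\zeta\) removes \(d_r\), and \(\kappa_{r+1}(X)\) is
defined.

\begin{lemma}\label{lem:obstructions}
The classes \(\kappa_r(X)\) are independent of the choices, and \(X\) is
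formal if and only if they all vanish. Given \(r\) and a finite
connected simplicial complex \(X\), one can decide whether
\(\kappa_3(X)=\cdots=\kappa_r(X)=0\).
\end{lemma}

\begin{proof}
Every isotopy is \(e^\zeta\) for a derivation \(\zeta\) which raises
weight. Suppose that it conjugates \(d_2+d_r+\cdots\) to
\(d_2+d'_r+\cdots\). Then \(e^{\ad\zeta}d_2-d_2\) vanishes in arities
less than \(r\), and equals \(d'_r-d_r\) in arity \(r\). Its lowest
nonzero component is that of \([\zeta,d_2]\). So \(d_r\) and \(d_r'\)
have the same class. If all classes vanish, the composites of the
successive isotopies converge to an isotopy from \(d\) to \(d_2\).

The simplicial cochains of \(X\) carry an explicit \(C_\infty\)-structure
quasi-isomorphic to \(A_{PL}(X)\) \cite{CG}. Transferring it to
cohomology through arity \(r\), and testing the successive classes,
is finite-dimensional linear algebra over \(\Q\).
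\end{proof}

\subsection{Presentation complexes}

For a based space \(Y\), put \(L(Y)=\bigoplus_{i\ge1}\pi_{2i+1}(Y)\),
with \(\pi_{2i+1}(Y)=\pi_{2i}(\Omega Y)\) in degree \(2i\).
The Samelson product on \(L(Y)\) is bilinear and antisymmetric, satisfies
the Jacobi identity, and is preserved by the action of \(\pi_1(Y)\).
We abbreviate \([b,u]\) to \(b\cdot u\), and \([b,[b',u]]\) to
\(b\cdot b'\cdot u\).

Let \(W\) be a finite wedge of odd-dimensional spheres, circles
included. A \emph{presentation complex} \(X\) is obtained by attaching
finitely many cells to \(W\), along elements \(r_j\) of \(\pi_1(W)\) or
homogeneous elements \(r_j\) of \(L(W)\). We call the spheres
\emph{generators} and the \(r_j\) \emph{relations}.

Let \(V\) have one basis element of degree \(n-1\) for each generator
of dimension \(n\). The wedge \(W\) is formal and has trivial cup
products. Its minimal Sullivan model is therefore the bar-cobar model
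\(\mathcal Q\) of \(H^*(W)\), whose homotopy Lie algebra is \(\LL(V)\).
Sullivan representatives of based maps from spheres define maps
\[
\iota:\pi_1(W)\longrightarrow\LL(V)_0,\qquad
\iota:L(W)\longrightarrow\LL(V).
\]
The first is a homomorphism for the Baker-Campbell-Hausdorff product.
With the usual sign conventions, the second preserves sums and brackets,
and \(\iota(\gamma u)=e^{\ad\iota(\gamma)}\iota(u)\) for
\(\gamma\in\pi_1(W)\). See \cite[Chapters 1, 2 and 4]{FHT2} or
\cite[Section 8]{FH}. Modulo brackets, the images of the generators form
a basis of \(V\). After an automorphism of \(\LL(V)\), and hence of
\(\mathcal Q\), we may assume that they are the given basis.
We write \(\log\gamma=\iota(\gamma)\), and we omit \(\iota\) in
positive degrees.

The next lemma is a standard description of cell attachments; compare
\cite{BFMT}.

\begin{lemma}\label{lem:model}
The complex \(X\) has the Lie model
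\[
\bigl(\LL(V\oplus\langle y_j\rangle),d\bigr),\qquad
dV=0,\qquad dy_j=\iota(r_j).
\]
\end{lemma}

\begin{proof}
The complex \(X\) is the mapping cone of a map \(\bigvee_jS^{k_j}\to W\).
On augmentation ideals, this map is modelled by
\(\mathcal Q^+\to\bigoplus_j\Q\sigma_j\), where the target has zero
product and a generator \(w\) maps to
\(\sum_j\langle w,\iota(r_j)\rangle\sigma_j\). The homotopy fibre of this
map models the augmentation ideal of \(A_{PL}(X)\). It is
\[
\mathcal Q^+\oplus C,\qquad C=\bigoplus_j\Q c_j,\qquad
Dw=d_{\mathcal Q}w+\sum_j\langle w,\iota(r_j)\rangle c_j,
\]
where \(DC=0\) and all products involving \(C\) vanish.

The proposed Lie model corresponds to a \(C_\infty\)-structure on
\(H^{>0}(W)\oplus C\). Its only nonzero operations send a word \(w\) in
\(H^{>0}(W)\) to \(\sum_j\langle w,\iota(r_j)\rangle c_j\). Define the
components of a morphism to \(\mathcal Q^+\oplus C\) by sending each such
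word to the corresponding generator of \(\mathcal Q\), each \(c_j\) to
itself, and every other word to zero. On a word in \(H^{>0}(W)\), the
morphism equation is the formula for \(Dw\). On a word containing some
\(c_j\), both sides are zero. The linear component is a
quasi-isomorphism on the subcomplex \(C\) and on the quotient by \(C\),
so it is a quasi-isomorphism.
\end{proof}

Put \(\mathfrak L(X)=\LL(V)/I\), where \(I\) is the ideal generated by
the \(\iota(r_j)\). Every element of \(I\) is a boundary in the model of
Lemma \ref{lem:model}. A complete graded Lie algebra is
\emph{quadratic} if it is isomorphic to some \(\LL(V')/(U)\), where
\(U\) is a graded subspace of weight two.

\begin{lemma}\label{lem:quadratic}
If \(\mathfrak L(X)\) is quadratic, then \(X\) is formal.
\end{lemma}

\begin{proof}
Lift \(V'\) to \(\LL(V)\), and choose \(V''\subset I\) so that
\(V'\oplus V''\) maps isomorphically to \(V\) modulo brackets. Then
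\(\LL(V)=\LL(V'\oplus V'')\), and \(I\) is generated by
\(V''\oplus U\). This subspace is a complement to \([\LL(V),I]\) in
\(I\). The components \(r_j^0\) of the \(\iota(r_j)\) in
\(V''\oplus U\) therefore span it, and
\[
\iota(r_j)=r_j^0+\sum_iw_{ji}\cdot r_i^0,
\]
where the \(w_{ji}\) lie in the augmentation ideal of the completed
enveloping algebra of \(\LL(V)\). The isotopy which fixes \(V\) and sends
\(y_j\) to \(y_j+\sum_iw_{ji}\cdot y_i\) identifies the model of Lemma
\ref{lem:model} with the model in which \(dy_j=r_j^0\).
After a linear change of the \(y_j\), some of them map to a basis of
\(V''\), and the others map into \(U\). The corresponding
\(C_\infty\)-algebra is the product of a commutative algebra with zero
differential and an acyclic algebra. Hence it is formal.
\end{proof}

\subsection{Closed manifolds}

Let \(X\) be a finite connected complex of dimension \(n\ge3\), and let
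\(N\ge2n+1\). Embed in \(\mathbb R^N\) a simplicial \(n\)-complex of the
same simple homotopy type, and let \(T\) be a smooth regular
neighbourhood. Define
\[
M(X)=\partial(T\times[0,1]),
\]
the double of \(T\), with corners rounded. The fold map \(M(X)\to T\) is
a retraction. By general position it induces isomorphisms on \(\pi_i\)
for \(i\le n\). Since \(T\times[0,1]\) is a parallelizable thickening in
the stable range, the diffeomorphism type of \(M(X)\) depends only on
\(N\) and the simple homotopy type of \(X\) \cite[Section 5]{Wall}.

A triangulation of \(M(X)\) can be computed from one of \(X\), using a
linear embedding and a second derived neighbourhood. Our relations will
be explicit sums of iterated products of translates of generators. Such
attaching maps have computable simplicial approximations, as in
\cite{CKMVW}. So all manifolds below are computable from their defining
data.

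A retract \(X\) of a formal space \(Z\) is formal. Indeed, the composite
\[
H^*(X)\longrightarrow H^*(Z)\simeq A_{PL}(Z)\longrightarrow A_{PL}(X)
\]
in the homotopy category induces an isomorphism on cohomology.
The following lemma is a case of the Poincar\'e dualization studied by
Milivojevi\'c, Stelzig and Zoller \cite{MSZ}. We include a proof for
our dimension range.

\begin{lemma}\label{lem:double}
The algebra \(H^*(M(X))\) depends only on \(N\) and the algebra
\(H^*(X)\). The manifold \(M(X)\) is formal if and only if \(X\) is
formal.
\end{lemma}

\begin{proof}
Write \(M=M(X)\) and \(H=H^*(X)\). Then \(H^*(M)=H\oplus J\), where
\(J\cong H^*(T,\partial T)\) lies in degrees at least \(N-n>n\).
We have \(J^2=0\) for degree reasons, and Poincar\'e duality identifies
the \(H\)-module \(J\) with the shifted dual of \(H\). This proves the
first assertion. If \(M\) is formal, so is its retract \(T\simeq X\).

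Suppose that \(X\) is formal. Let \(A\) be its minimal Sullivan model,
with a map \(A\to H\) inducing the identity on cohomology. The fold map
is injective on cohomology and bijective below degree \(N-n\). It
therefore has a relative Sullivan model \(A\to A\otimes\Lambda Z\) with
\(Z\) in degrees at least \(N-n\). By base change
\cite[Section 14]{FHT}, \(H\otimes\Lambda Z\) is a model of \(M\).
It is the sum of \(H\) and the differential ideal
\(B=H\otimes\Lambda^+Z\) of elements of degree greater than \(n\).
Thus \(H^*(B)=J\).

Choose a linear form \(\int\) on \(B^N\) which sends each cocycle to the
value of its class on \([M]\), and extend it by zero in other degrees.
By duality there is a unique map \(\chi:B\to J\) such that
\[
\langle\chi(b)h,[M]\rangle=\textstyle\int bh\qquad(h\in H).
\]
It is \(H\)-linear and sends each cocycle to its class. It kills
\(B\cdot B\), because \(2(N-n)>N\). Hence
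\(\mathrm{id}\oplus\chi:H\oplus B\to H\oplus J\) is a quasi-isomorphism
of CDGAs.
\end{proof}

\section{From Diophantine equations to boundary systems}
\label{sec:systems}

\subsection{Boundary systems}

Put
\[
R=\Z[t_1^{\pm1},\ldots,t_m^{\pm1}]\ \subset\
\Rh=\Q[[x_1,\ldots,x_m]],\qquad t_k=e^{x_k}.
\]
Let \(\partial_k=\partial/\partial x_k\), and let \(\varepsilon_k\) be
the substitution \(x_k=0\). Both preserve \(R\). On \(R\), we have
\(\partial_kt^s=s_kt^s\) for \(s\in\Z^m\), and \(\varepsilon_k\) sets
\(t_k=1\).

\begin{definition}\label{def:system}
A \emph{boundary system} \(\Sigma(g)\) in \(m\) variables is a finite
list of equations for a tuple \(f=(f_1,\ldots,f_n)\), each of one of the
types
\begin{align}
\partial_k(\lambda f)&=\partial_l(\mu f),\qquad k\ne l,
\tag{D}\label{eq:D}\\
\varepsilon_k(\lambda f-g_i)&=0.\tag{B}\label{eq:B}
\end{align}
Here \(\lambda f\) and \(\mu f\) are integer linear combinations of the
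unknowns, possibly zero. The tuple \(g=(g_i)\), with one entry for each
equation of type \eqref{eq:B}, is the \emph{data}.
\end{definition}

These equations are homogeneous for the degree in \(x_1,\ldots,x_m\).
We say that \(\Sigma(g)\) is \emph{solvable in degree \(\nu\)} if it is
solvable in \(\Rh\) after \(g\) is replaced by its part of degree
\(\nu\). It is solvable in \(\Rh\) if and only if it is solvable in
every degree.

Fix a recursively enumerable set \(S\subseteq\N\). There are integer
polynomials \(P\) and \(P'\) such that, for all \(j\in\N\),
\begin{equation}\label{eq:H10}
\begin{aligned}
j\in S&\iff P(j,k_1,\ldots,k_9)=0\ \text{ for some }k\in\N^9\\
&\iff P'(s_1,\ldots,s_{11},j)=0\ \text{ for some }s\in\Z^{11}.
\end{aligned}
\end{equation}
The first line is the nine unknowns theorem of Matiyasevich
\cite{Jones}. The second follows from Sun \cite[Theorem 1.1(ii)]{Sun},
since the nonzero integers are exactly the products \((2a+1)(3b+1)\).

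\subsection{Laurent polynomial solutions}

\begin{proposition}\label{prop:laurent}
There are a boundary system in \(13\) variables and a computable
sequence of data \(g_j\) in \(R\) such that \(\Sigma(g_j)\) is solvable
in \(R\) if and only if \(j\in S\). Every \(\Sigma(g_j)\) is solvable in
\(\Rh\).
\end{proposition}

\begin{proof}
Multiplication of \(P'\) by \(2s_1+1\) preserves \eqref{eq:H10}, so we
assume that \(P'\) has this factor. Write \(P'=\sum_Ic_Is^I\), with
\(I\in\N^{12}\), and let \(1_k\) be the \(k\)-th unit multi-index.
Take unknowns \(f_I\) for \(|I|\le\deg P'\), and
\(F_2,\ldots,F_{11}\). Impose
\[
\begin{gathered}
\partial_kf_I=\partial_{13}f_{I+1_k}\quad(k\le12,\ |I|<\deg P'),\qquad
\partial_{13}\Bigl(\sum_Ic_If_I\Bigr)=0,\\
\varepsilon_kF_k=0\quad(2\le k\le11),\qquad
\varepsilon_1\Bigl(f_0-\sum_kF_k-t_{12}^jt_{13}\Bigr)=0.
\end{gathered}
\]
Suppose that \(P'(s)=0\) with \(s\in\Z^{12}\) and \(s_{12}=j\). Then
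\(f_I=s^I\,t_1^{s_1}\cdots t_{12}^{s_{12}}t_{13}\) solves the first line.
The element \(\varepsilon_1f_0-t_{12}^jt_{13}\) lies in the ideal
generated by \(t_2-1,\ldots,t_{11}-1\), which gives the \(F_k\).
The same formulas with \(s=(-\frac12,0,\ldots,0,j)\) give a solution in
\(\Rh\) for every \(j\).

Conversely, take a solution in \(R\). For \(s\in\Z^{12}\), let
\(f_I(s)\) be the coefficient of
\(t_1^{s_1}\cdots t_{12}^{s_{12}}t_{13}\) in \(f_I\). The first line
gives \(f_I(s)=s^If_0(s)\), and then \(P'(s)f_0(s)=0\). The second gives
\(\varepsilon_1\cdots\varepsilon_{11}f_0=t_{12}^jt_{13}\). So
\(f_0(s)\ne0\) for some \(s\) with \(s_{12}=j\), and \(j\in S\).
\end{proof}

\subsection{Power series solutions}

Take \(m=12\). Write \(x=x_{10}\), \(x'=x_{11}\), \(y=x_{12}\), and
\(\mathcal S=\Q[[x_1,\ldots,x_{11}]]\). Call a linear operator \(T\) on
\(\mathcal S\) \emph{definable} if some boundary system with zero data
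has two unknowns \(F,F'\) with the following property: as the solution
in \(\Rh\) varies, \((\varepsilon_yF,\varepsilon_yF')\) ranges over
exactly the pairs \((u,Tu)\) with \(u\in\mathcal S\).
The identity is definable. Integer linear combinations and composites of
definable operators are definable, since their systems can be joined by
equations of type \eqref{eq:B} at \(y=0\).

\begin{lemma}\label{lem:definable}
The operators \(x_l\partial_i\), for \(i,l\le11\), are definable.
So is the substitution \(\sigma\) which replaces \(x'\) by \(x'-x\).
\end{lemma}

\begin{proof}
We may use any equation \(\sum_k\partial_k(\lambda_kf)=0\). Indeed,
\(\partial_y\) is surjective on \(\Rh\), so this equation is equivalent
to the existence of \(F_1,\ldots,F_{11}\) with
\[
\partial_k(\lambda_kf)=\partial_yF_k\quad(k\le11),\qquad
\partial_y\Bigl(\lambda_{12}f+\sum_kF_k\Bigr)=0.
\]
Given \(u\in\mathcal S\), the equations
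\((\partial_l-\partial_y)G=0\) and \(\varepsilon_yG=u\) have a unique
solution. It is obtained from \(u\) by replacing \(x_l\) by \(x_l+y\).
The further equations
\[
(\partial_l-\partial_y)F=\partial_iG,\qquad \varepsilon_lF=0
\]
have the unique solution \(F=x_l\partial_iG\), and
\(\varepsilon_yF=x_l\partial_iu\).

For \(\sigma\), take \(x_l=x\) and impose instead
\[
(\partial_x+\partial_{x'}-\partial_y)F=0,\qquad \varepsilon_x(F-G)=0.
\]
With the other variables suppressed, the unique solution is
\(F=u(x+y,x'-x)\). Thus \(\varepsilon_yF=\sigma u\).
\end{proof}

\begin{proposition}\label{prop:series}
There are a boundary system in \(12\) variables and a computable
sequence of data \(g_j\) in \(R\) such that \(\Sigma(g_j)\) is solvable
in \(\Rh\) if and only if \(j\notin S\). The degrees in which it is not
solvable are the numbers \(j+k_1+\cdots+k_9\) with \(k\in\N^9\) and
\(P(j,k)=0\).
\end{proposition}

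\begin{proof}
Put \(\theta_0=x\partial_x+x'\partial_{x'}\),
\(\theta_i=x_i\partial_i\) for \(1\le i\le9\), and
\[
D=(1-\sigma)\partial_x-\theta_0\partial_{x'}.
\]
By Lemma \ref{lem:definable}, the operators
\(P(\theta_0,\ldots,\theta_9)\) and
\[
D\circ x=(1-\sigma)(x\partial_x+1)-\theta_0\,x\partial_{x'},\qquad
D\circ x'=(1-\sigma)x'\partial_x-\theta_0(x'\partial_{x'}+1)
\]
are definable. Hence the equation
\begin{equation}\label{eq:master}
P(\theta_0,\ldots,\theta_9)u_0+D(xu_1+x'u_2)
=(t_{10}-1)^j\,t_{11}\,t_1\cdots t_9
\end{equation}
for \(u_0,u_1,u_2\in\mathcal S\) is equivalent, degree by degree, to a
boundary system in which only the data depend on \(j\).

The left side preserves the joint eigenspaces of
\(\theta_0,\ldots,\theta_9\), which are finite dimensional. Consider the
eigenspace with eigenvalues \((k_0,\ldots,k_9)\). If
\(P(k_0,\ldots,k_9)\ne0\), the equation is solvable there. Otherwise it
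is solvable there exactly when the corresponding component of the right
side lies in the image of \(D\).

Pair a polynomial \(\phi(s,h)\) with a series \(u(x,x')\) by applying
\(\phi(\partial_x,\partial_{x'})\) to \(u\) and evaluating at zero.
The pairing of \(\phi\) with \(t_{10}^at_{11}^b\) is \(\phi(a,b)\).
If \(\phi\) is homogeneous of degree \(k_0\), it annihilates the image
of \(D\) exactly when
\[
s\bigl(\phi(s,h)-\phi(s-h,h)\bigr)=k_0h\,\phi(s,h).
\]
One solution is \(\phi_{k_0}=\prod_{0\le i<k_0}(s-ih)\). For any other
solution, the rational function \(\phi(s,1)/\phi_{k_0}(s,1)\) is
invariant under \(s\mapsto s-1\), so it is constant.

The coefficient of \(x_1^{k_1}\cdots x_9^{k_9}\) in \(t_1\cdots t_9\) is
nonzero. The pairing of \(\phi_{k_0}\) with \((t_{10}-1)^jt_{11}\) is
\[
\sum_{a=0}^j(-1)^{j-a}\binom ja\phi_{k_0}(a,1)
=\begin{cases}j!,&k_0=j,\\0,&k_0\ne j.\end{cases}
\]
So \eqref{eq:master} fails precisely in the eigenspaces with \(k_0=j\)
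and \(P(j,k_1,\ldots,k_9)=0\).
\end{proof}

\section{From solutions to equivalences}\label{sec:forward}

In this section and the next, \(\Sigma\) is a boundary system in
\(m\ge5\) variables.

\subsection{Differentiation in homotopy groups}

Let \(Y\) be the following presentation complex. Its generators are a
circle \(\tau\), three-spheres \(q,c,a_k,p_k,e_k\), and five-spheres
\(z_k\), for \(1\le k\le m\). Its relations are
\begin{align}
&\tau b=b\quad(b\in\{q,c,p_k,e_k\}),\qquad
 \tau z_k=z_k+[p_k,q],\label{eq:Y1}\\
&[q,a_k]=0,\qquad [z_k,a_k]=0,\qquad [e_k,a_k]=[p_k,c],\label{eq:Y2}\\
&[p_k,a_l]=[z_k,a_l]=[e_k,a_l]=[p_k,p_l]=0\quad(k\ne l).\label{eq:Y3}
\end{align}
Then \(\dim Y=8\) and \(\pi_1(Y)=\langle\tau\rangle\cong\Z\). Put
\(\mathfrak g=\mathfrak L(Y)\) and \(\xi=\log\tau\).

Define an additive map \(\omega\) on \(R\), with values in degree
\(2m\), by
\[
\omega(t^s)=(\tau^{s_m}a_m)\cdot\,\cdots\,\cdot
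(\tau^{s_2}a_2)\cdot(\tau^{s_1}a_1).
\]
We use this notation both in the homotopy of the wedge of generators and
in \(L(Y)\). After completion, \(\tau\) acts by \(e^{\ad\xi}\). There
\(\omega\) extends to a continuous linear map on \(\Rh\), which sends
\(x_1^{i_1}\cdots x_m^{i_m}\) to the same bracket with entries
\((\ad\xi)^{i_k}a_k\).

\begin{lemma}\label{lem:calculus}
The following hold in \(L(Y)\) for \(f\in R\), and in \(\mathfrak g\)
for \(f\in\Rh\):
\[
z_k\cdot\omega(f)=q\cdot p_k\cdot\omega(\partial_kf),\qquad
e_k\cdot\omega(f)=e_k\cdot\omega(\varepsilon_kf).
\]
\end{lemma}

\begin{proof}
Apply \(\tau^s\), for \(s\in\Z\), to \eqref{eq:Y2} and \eqref{eq:Y3}.
We find that \(q\) commutes with every \(\tau^sa_l\), that \(p_k\) and
\(e_k\) commute with \(\tau^sa_l\) for \(l\ne k\), and that
\([e_k,\tau^sa_k]=[p_k,c]\) is independent of \(s\). Since
\(\tau^{-s}z_k=z_k-s[p_k,q]\), we also have
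\[
[z_k,\tau^sa_l]=-s\,\tau^s[[p_k,q],a_l]
=s\,(q\cdot p_k\cdot\tau^sa_l),
\]
which is zero for \(l\ne k\). Bracketing is a derivation, so both
identities follow for monomials, and hence on \(R\). They extend to
\(\Rh\) by continuity, because the rational span of \(R\) is dense.
\end{proof}

\subsection{The complex of a boundary system}

\begin{definition}\label{def:X}
Let \(g\) be data in \(R\). The presentation complex \(X(g)\) is
obtained from \(Y\) as follows. For each unknown \(f_i\), add a
generator \(u_i\) of dimension \(2m+1\). For each equation \eqref{eq:D},
add two generators \(v,v'\) of dimension \(2m+3\) and the relations
\begin{equation}\label{eq:LD}
z_k\cdot\lambda u=q\cdot v,\qquad
z_l\cdot\mu u=q\cdot v',\qquad
p_l\cdot v=p_k\cdot v'.
\end{equation}
For each equation \eqref{eq:B}, add the relation
\begin{equation}\label{eq:LB}
e_k\cdot\bigl(\lambda u-\omega(g_i)\bigr)=0.
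\end{equation}
\end{definition}

The complex \(X(g)\) has fundamental group \(\Z\) and dimension at most
\(2m+6\). Write \(\mathcal L(g)\) for its Lie model from Lemma
\ref{lem:model}. This model is minimal. The same formulas define
\(\mathcal L(g)\) for data in \(\Rh\). The part of \(g\) of degree
\(\nu\) enters the differential only in arity \(\nu+m+1\).

We also regard \eqref{eq:LD} and \eqref{eq:LB} as equations in the
unknowns \(u_i,v,v'\), and call them the \emph{Lie system}. Suppose that
\(f\) solves \(\Sigma(g)\) in \(R\) or \(\Rh\). By Lemma
\ref{lem:calculus} and \([p_k,p_l]=0\), the elements
\begin{equation}\label{eq:solution}
\bar u_i=\omega(f_i),\qquad
\bar v=p_k\cdot\omega(\partial_k\lambda f),\qquad
\bar v'=p_l\cdot\omega(\partial_l\mu f)
\end{equation}
solve the Lie system in \(L(Y)\) or \(\mathfrak g\), respectively.

We need two ways to change the fundamental group. Let \(K\) be the
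two-complex of a finite presentation of \(\pi\), with generators
\(\tau,\gamma_1,\gamma_2,\ldots\), where \(\tau\) has infinite order.
Gluing along the circle \(\tau\) gives
\[
Y^K=K\cup_\tau Y,\qquad X^K(g)=K\cup_\tau X(g).
\]
If \(\varphi:\pi\to\Z\) is a surjection, choose the presentation so that
\(\varphi(\tau)=1\) and \(\varphi(\gamma_i)=0\). Let \(X^\varphi(g)\) be
obtained from \(X^K(g)\) by adding the relations
\begin{equation}\label{eq:extra}
\gamma_ib=b\qquad(b\in\{q,c,p_k,e_k,z_k\}).
\end{equation}
All these spaces are presentation complexes with fundamental group
\(\pi\). Collapsing the circles \(\gamma_i\) extends to a retraction
\(X^\varphi(g)\to X(g)\). For \(K=S^1\), both \(X^K(g)\) and
\(X^\varphi(g)\) equal \(X(g)\).

\begin{proposition}\label{prop:zero}
The ideal defining \(\mathfrak g\) is generated by the weight-two parts
of the relations of \(Y\). If \(\pi\) is \(1\)-formal, then
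\(X^\varphi(0)\) is formal. In particular, \(X(0)\) is formal.
\end{proposition}

\begin{proof}
Let \(\gamma\) be a generator of \(\pi\), and put \(\eta=\log\gamma\).
The operator \(U=\sum_{i\ge0}(\ad\eta)^i/(i+1)!\) is invertible, and
\[
\begin{aligned}
e^{\ad\eta}b-b&=U[\eta,b],\\
e^{\ad\eta}z_k-z_k-\varphi(\gamma)[p_k,q]
&=U\bigl([\eta,z_k]-\varphi(\gamma)[p_k,q]\bigr)
 +\varphi(\gamma)(U-1)[p_k,q].
\end{aligned}
\]
The last term lies in the ideal generated by \([\eta,p_k]\) and
\([\eta,q]\). Extend \(\varphi\) to a Lie homomorphism from the Malcev
Lie algebra \(\mathfrak m=\mathfrak L(K)\) to \(\Q\). Then
\eqref{eq:Y1} and \eqref{eq:extra} generate the same ideal as
\begin{equation}\label{eq:infinitesimal}
[\eta,b]=0\quad(b\in\{q,c,p_k,e_k\}),\qquad
[\eta,z_k]=\varphi(\eta)[p_k,q],
\end{equation}
where \(\eta\) runs over the logarithms of the generators. For
\(K=S^1\), this proves the first assertion.

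In any quotient, the elements \(\eta\in\mathfrak m\) satisfying
\eqref{eq:infinitesimal} form a closed subalgebra, because they commute
with \([p_k,q]\). We may therefore impose \eqref{eq:infinitesimal} on
any other set of topological generators of \(\mathfrak m\). Take the
generators of a quadratic presentation. The remaining relations are
\eqref{eq:Y2}, \eqref{eq:Y3}, \eqref{eq:LD}, and \eqref{eq:LB} with
\(g=0\). They all have weight two. Thus \(\mathfrak L(X^\varphi(0))\) is
quadratic, and Lemma \ref{lem:quadratic} applies.
\end{proof}

\subsection{Translation by a solution}

\begin{proposition}\label{prop:forward}
Let \(g\) be data in \(R\).
\begin{enumerate}
\item If \(\Sigma(g)\) is solvable in \(R\), then \(X^K(g)\) is simple
homotopy equivalent to \(X^K(0)\).
\item If \(\Sigma(g)\) is solvable in \(\Rh\) and \(\pi\) is
\(1\)-formal, then \(X^\varphi(g)\) is formal.
\item If \(\Sigma(g)\) is solvable in all degrees less than \(\nu\),
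then \(\kappa_r(X(g))=0\) for \(3\le r\le\nu+m\).
\end{enumerate}
\end{proposition}

\begin{proof}
With the notation of \eqref{eq:solution}, consider the substitution
\begin{equation}\label{eq:translate}
u_i\longmapsto u_i+\bar u_i,\qquad
v\longmapsto v+\bar v,\qquad v'\longmapsto v'+\bar v'.
\end{equation}
In case (1), it defines a self-map of the wedge of \(Y^K\) with the new
generators. This map is the identity on \(Y^K\) and on the relative
cellular chains of the universal cover. So it is a simple homotopy
equivalence. Since \eqref{eq:solution} solves the Lie system, the map
carries the relations with data \(g\) to those with data zero. It
therefore extends to the required simple homotopy equivalence.

Next let \(g'\) be data in \(\Rh\), and let \(f\) solve
\(\Sigma(g-g')\) in \(\Rh\). Let \(y\) be a generator of
\(\mathcal L(g)\) belonging to a relation \(r(g)\) of the Lie system.
The substitution \eqref{eq:translate} carries \(r(g)\) to \(r(g')\) plus
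an element of the ideal defining \(\mathfrak g\). This element is
\(dw_y\) for some \(w_y\) in the Lie model of \(Y\). The element \(w_y\)
has no linear term, since its degree is at least \(2m+3\) and the
generators of that model have degree at most \(7\). Extend
\eqref{eq:translate} by \(y\mapsto y+w_y\), and by the identity on all
other generators. This is an isotopy from \(\mathcal L(g)\) to
\(\mathcal L(g')\).

For \(g'=0\), the same formulas identify the Lie models of
\(X^\varphi(g)\) and \(X^\varphi(0)\). So (2) follows from Proposition
\ref{prop:zero}.

For (3), let \(g'\) be the part of \(g\) of degree at least \(\nu\). The
differentials of \(\mathcal L(g')\) and \(\mathcal L(0)\) agree through
arity \(\nu+m\). An isotopy which makes the second differential
quadratic thus removes the components of arities \(3,\ldots,\nu+m\) from
the first.
\end{proof}

\section{From equivalences to solutions}\label{sec:converse}

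A solution of the Lie system need not have the form \eqref{eq:solution}.
We use a representation to extract a solution of \(\Sigma(g)\) from it.

\subsection{A representation of the relations}

Let \(\mathcal O=\Z[t^{\pm1}]\) and \(\partial=t\,d/dt\). Put
\[
\mathcal N=\mathcal O\alpha\oplus\mathcal O\beta\oplus\mathcal O\gamma
\oplus\Z\delta\oplus\Z\eta,
\]
where \(\alpha,\ldots,\eta\) are formal symbols. Let \(\tau\) act by
multiplication by \(t\) on the first three summands, and as the identity
on the last two. Define four operators by
\[
\mathsf p(f\alpha)=f\beta,\quad \mathsf p(\delta)=\eta,\qquad
\mathsf q(f\beta)=f\gamma,\qquad
\mathsf z(f\alpha)=(\partial f)\gamma,\qquad
\mathsf e(f\alpha)=f(1)\eta,
\]
and by zero on the summands not listed. The operators
\(\mathsf p,\mathsf q,\mathsf e\) commute with \(\tau\), and
\begin{equation}\label{eq:weyl}
\tau\mathsf z\tau^{-1}-\mathsf z=[\mathsf p,\mathsf q].
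\end{equation}
Indeed, both sides send \(f\alpha\) to \(-f\gamma\) and kill the other
summands.

Let \(\mathcal V=\bigoplus_{i=0}^m\mathcal N^{\otimes i}\), with the
diagonal action of \(\tau\). For \(n\in\mathcal N\), let \(A_k(n)\) send
\(w\in\mathcal N^{\otimes(k-1)}\) to \(w\otimes n\), and kill the other
tensor powers. We represent the generators of \(Y\) on \(\mathcal V\) as
follows. The elements \(p_k,z_k,e_k\) act by
\(\mathsf p,\mathsf z,\mathsf e\) on the \(k\)-th factor, and by zero if
there are fewer than \(k\) factors. The element \(q\) acts by the sum of
the actions of \(\mathsf q\) on all factors. Finally,
\[
a_k=A_k(\alpha),\qquad c=\sum_{k=1}^mA_k(\delta).
\]
These definitions give
\[
\tau A_l(n)\tau^{-1}=A_l(\tau n),\qquad
[q,A_l(n)]=A_l(\mathsf qn),\qquad
[p_k,A_l(n)]=\begin{cases}A_k(\mathsf pn),&l=k,\\0,&l\ne k,\end{cases}
\]
and the analogues of the last formula for \(z_k\) and \(e_k\).
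The relations \eqref{eq:Y1}, with \(\tau\) acting by conjugation, follow
from these formulas and \eqref{eq:weyl}. The relations \eqref{eq:Y2}
follow from \(\mathsf q\alpha=\mathsf z\alpha=0\) and
\(\mathsf e\alpha=\mathsf p\delta\). The relations \eqref{eq:Y3} hold
because the operators concern different factors.

There is also a completed version. Replace \(\Z\) by \(\Q\) and
\(\mathcal O\) by \(\Q[x]\). Take \(\partial=d/dx\), and let
\(\mathsf e\) evaluate at \(x=0\). Give
\[
x^i\alpha,\quad x^i\beta,\quad x^i\gamma,\quad\delta,\quad\eta
\qquad\text{the weights}\qquad i+1,\quad i+2,\quad i+3,\quad1,\quad2.
\]
Let \(\widehat{\mathcal V}\) be the completion of the resulting sum of
tensor powers with respect to total weight. Let \(\xi\) act on
\(\mathcal N\) by \(x\) on the first three summands and by zero on the
last two, and on tensor powers by the sum over all factors. Then \(\xi\)
and all the other generators raise weight by exactly one. The relations
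hold with \(\tau=e^\xi\), by the same calculation. So \(\mathfrak g\)
acts on \(\widehat{\mathcal V}\), compatibly with weights.

\begin{lemma}\label{lem:AH}
There is an additive map \(L(Y^K)\to\operatorname{End}(\mathcal V)\)
which takes Samelson products to commutators and takes \(\tau^sb\) to
\(\tau^sb\tau^{-s}\), for each generator \(b\ne\tau\) of \(Y\) and each
\(s\in\Z\).
\end{lemma}

\begin{proof}
Since \(\tau\) has infinite order, the universal cover of \(Y^K\)
contains a copy of the universal cover \(\widetilde Y\). The rest of the
cover is attached to it along the line covering \(\tau\). This line is
contractible, so the cover retracts onto \(\widetilde Y\). Hence
\(L(Y)\to L(Y^K)\) has a left inverse preserving brackets, and it is
enough to treat \(Y\).

Collapse the line in \(\widetilde Y\). The resulting complex is obtained
from the wedge of the spheres \(\tau^sb\) by attaching cells along all
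translates of the relations. Its Adams-Hilton model \cite{AH} is the
free associative ring on the \(\tau^sb\) and these cells. The \(\tau^sb\)
are cycles, and the differential of a cell is its relation, written with
commutators. Sending the cells to zero thus gives a ring homomorphism
\(H_*(\Omega\widetilde Y;\Z)\to\operatorname{End}(\mathcal V)\).
Compose it with the Hurewicz map, which takes Samelson products to
commutators.
\end{proof}

Write \(\mathfrak g^{>r}\) for the ideal of elements of weight greater
than \(r\).

\begin{proposition}\label{prop:extract}
If the Lie system is solvable in \(L(Y^K)\), then \(\Sigma(g)\) is
solvable in \(R\). If it is solvable in
\(\mathfrak g/\mathfrak g^{>r}\), then \(\Sigma(g)\) is solvable in all
degrees less than \(r-m\).
\end{proposition}

\begin{proof}
In the first case, Lemma \ref{lem:AH} gives a solution in
\(\operatorname{End}(\mathcal V)\). For an operator \(w\), let \(\ev(w)\)
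be the component of \(w(1)\) in \(\mathcal N^{\otimes m}\), where
\(1\in\mathcal N^{\otimes0}\). The operators \(q,p_k,z_k,e_k\) kill
\(1\) and preserve tensor length. So \(\ev(b\cdot w)=b\ev(w)\) if \(b\)
is one of them.

The summands of \(\mathcal N^{\otimes m}\) are indexed by words of length
\(m\) in \(\alpha,\ldots,\eta\). We regard their coefficients as elements
of \(R\), using the variable \(t_k\) in position \(k\). In
\(\omega(t^s)\), only the product with its factors in the order
\(m,\ldots,1\) acts nontrivially on \(1\). Hence
\(\ev(\omega(f))=f\alpha^{\otimes m}\) for \(f\in R\).

Let \(f_i\) be the coefficient of \(\alpha^{\otimes m}\) in
\(\ev(u_i)\). In the words below, all unspecified letters are
\(\alpha\). For an equation \eqref{eq:D}, let \(h\) be the coefficient
in \(\ev(v)\) of the word with \(\beta\) in position \(k\). Let \(h'\)
be the coefficient in \(\ev(v')\) of the word with \(\beta\) in position
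\(l\). Apply \(\ev\) to the Lie system and compare coefficients:
\[
\begin{array}{lll}
\text{Equation}&\text{Word}&\text{Result}\\ \hline
z_k\cdot\lambda u=q\cdot v&\gamma\text{ in position }k
 &\partial_k(\lambda f)=h\\
z_l\cdot\mu u=q\cdot v'&\gamma\text{ in position }l
 &\partial_l(\mu f)=h'\\
p_l\cdot v=p_k\cdot v'&\beta\text{ in positions }k,l&h=h'\\
e_k\cdot(\lambda u-\omega(g_i))=0&\eta\text{ in position }k
 &\varepsilon_k(\lambda f-g_i)=0
\end{array}
\]
Thus \(f\) solves \(\Sigma(g)\).

In the second case, lift the solution to \(\mathfrak g\) and make the
same calculation in \(\widehat{\mathcal V}\), modulo weights greater
than \(r\). The parts of \(f,g\) of degree \(\nu\), and the parts of
\(h,h'\) of degree \(\nu-1\), enter the table in weight \(\nu+m+1\).
So the equations hold in degree \(\nu\) whenever \(\nu+m+1\le r\).
\end{proof}

\subsection{The first nonzero obstruction}

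\begin{theorem}\label{thm:formal-complex}
The complex \(X(g)\) is formal if and only if \(\Sigma(g)\) is solvable
in \(\Rh\). If \(\nu\) is the least degree in which \(\Sigma(g)\) is not
solvable, the first nonzero obstruction of \(X(g)\) is
\(\kappa_{\nu+m+1}\).
\end{theorem}

\begin{proof}
Suppose that \(\kappa_3=\cdots=\kappa_r=0\). There is an isotopy
\(\Psi\) of \(\mathcal L(g)\) with \(\Psi d=d'\Psi\), where \(d'-d_2\)
has only components of arity greater than \(r\). Let
\[
\rho:\mathcal L(g)\longrightarrow\mathfrak g/\mathfrak g^{>r}
\]
be the Lie algebra map which sends \(\xi,q,c,a_k,p_k,e_k,z_k\) to their
classes, and all other generators to zero. The weight-two part of each
relation of \(Y\) vanishes in \(\mathfrak g\), by Proposition
\ref{prop:zero}. Each term of weight two in the other relations contains
an unknown. Hence \(\rho d_2=0\), and so \(\rho d'=0\).

It follows that \(\rho\Psi\) kills all relations of \(X(g)\). In
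particular, it induces an endomorphism \(\psi\) of the nilpotent Lie
algebra \(\mathfrak g/\mathfrak g^{>r}\). This endomorphism is the
identity modulo brackets, so it is invertible. The map
\(\psi^{-1}\rho\Psi\) kills all relations and sends the generators of
\(\mathfrak g\) to their classes. The images of \(u_i,v,v'\) under it
therefore solve the Lie system. By Proposition \ref{prop:extract},
\(\Sigma(g)\) is solvable in all degrees less than \(r-m\).

Proposition \ref{prop:forward}(3) gives the converse implication. Both
assertions now follow from Lemma \ref{lem:obstructions}.
\end{proof}

\subsection{The homotopy type}

\begin{theorem}\label{thm:type}
Let \(N\ge4m+13\). The following are equivalent:
\begin{enumerate}
\item \(\Sigma(g)\) is solvable in \(R\);
\item \(X^K(g)\) and \(X^K(0)\) are homotopy equivalent;
\item the \(N\)-manifolds \(M(X^K(g))\) and \(M(X^K(0))\) are
diffeomorphic;
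\item these manifolds are homotopy equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:forward}(1) and uniqueness of thickenings, (1)
implies (2) and (3). Clearly (3) implies (4).

Assume (2) or (4). Then there is a map \(X^K(g)\to X^K(0)\) inducing
isomorphisms on \(\pi_i\) for \(i\le8\). In case (4), it is the composite
of the inclusion of one half of the double, the homotopy equivalence,
and the fold map. Collapsing the spheres \(u_i,v,v'\) extends to a
retraction \(X^K(0)\to Y^K\), because zero solves the Lie system with
zero data. Let \(F:X^K(g)\to Y^K\) be the composite of the two maps.

All cells outside \(Y^K\) have dimension at least \(2m+1\ge11\). Hence
\(F|_{Y^K}\) induces isomorphisms on \(\pi_i\) for \(i\le8\). A map
between connected complexes of dimension at most \(8\) with this
property is a homotopy equivalence \cite[Theorem 1]{Whitehead}.
Composing \(F\) with a homotopy inverse and using homotopy extension, we
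obtain a retraction \(X^K(g)\to Y^K\). The images of \(u_i,v,v'\) under
this retraction solve the Lie system in \(L(Y^K)\). Proposition
\ref{prop:extract} gives (1).
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (2), and choose a surjection \(\varphi:\pi\to\Z\). Take the system
and data of Proposition \ref{prop:series}. The complexes
\(X^\varphi(g_j)\) have dimension at most \(30\), so we may form the
\(N\)-manifolds
\[
M_j=M(X^\varphi(g_j)).
\]
They have fundamental group \(\pi\). The data do not enter the components
\(d_1,d_2\) of the Lie model. So the algebra \(H^*(X^\varphi(g_j))\) is
independent of \(j\), and by Lemma \ref{lem:double} so is \(H^*(M_j)\).

If \(j\notin S\), then \(X^\varphi(g_j)\) is formal by Proposition
\ref{prop:forward}(2). If \(j\in S\), it retracts onto \(X(g_j)\), which
is not formal by Theorem \ref{thm:formal-complex}. Lemma
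\ref{lem:double} now gives (3).

Taking \(S\) nonrecursive shows that (3) implies (1).

Finally, suppose that (2) fails. If \(\pi\) is not \(1\)-formal, no
manifold with fundamental group \(\pi\) is formal, so the problem is
trivially decidable. If \(b_1(\pi)=0\), the value of \(m_r\) on classes
of positive degree has degree at least \(r+2\). Thus only the
obstructions with \(r\le N-2\) can be nonzero, and Lemma
\ref{lem:obstructions} provides an algorithm. In both cases (1) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Take the manifolds \(M_j\) above for \(\pi=\Z\) and a nonrecursive \(S\),
and let \(H\) be their cohomology algebra. By Lemma
\ref{lem:obstructions}, we can test whether
\(\kappa_3(M_j)=\cdots=\kappa_r(M_j)=0\). If the test fails, \(M_j\) is
not formal. An algorithm for the manifolds which pass the test would
therefore decide \(S\). The vanishing of \(\kappa_3\) and \(\kappa_4\)
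implies that of \(\mathcal F\) and \(\mathcal P\) \cite[Sections 2 and
3]{YL}. This proves (1).

A computable bound as in (2) would reduce formality of \(M_j\) to the
same test, with \(r\) computable from \(j\). This would also decide
\(S\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homeo}]
Choose a finite presentation of \(\pi\) with a generator \(\tau\) of
infinite order, and let \(K\) be its two-complex. Take the system and
data of Proposition \ref{prop:laurent}. Here \(m=13\), so
\(4m+13=65\). Put
\[
M_*=M(X^K(0)),\qquad M_j=M(X^K(g_j)).
\]
Theorem \ref{thm:type} gives (1) and (2), and a nonrecursive \(S\) gives
undecidability. For \(\pi=\Z\), take \(K=S^1\). Every \(\Sigma(g_j)\) is
solvable in \(\Rh\), so all these manifolds are formal by Theorem
\ref{thm:formal-complex} and Lemma \ref{lem:double}. Their cohomology
algebras agree, as in the proof of Theorem \ref{thm:main}.
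\end{proof}

\subsection*{The obstruction range and the remaining cases}

For the complexes used in Theorem \ref{thm:main}, the obstruction range
is explicit. If \(j\in S\), Proposition \ref{prop:series} and Theorem
\ref{thm:formal-complex} show that the first nonzero obstruction of
\(X(g_j)\) has arity
\[
13+j+\min\{k_1+\cdots+k_9:\ k\in\N^9,\ P(j,k)=0\}.
\]
Computing the successive obstructions of this complex is therefore a
search for a solution of a Diophantine equation. This is compatible with
the proposal of \cite{YL} to construct a tensor in each arity. A complete
sequence of such tensors would eventually detect every nonformal
manifold, but no algorithm could tell when enough of them had been
checked.

The bound \(65\) comes from the number of unknowns in \eqref{eq:H10} and
from the stable range for thickenings. We do not expect it to be
optimal. The proofs of Theorems \ref{thm:main} and \ref{thm:range}
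already work for \(N\ge61\). We do not determine the least dimension in
which either problem is undecidable for \(\pi=\Z\), and Theorem
\ref{thm:homeo} does not cover infinite torsion groups.

\end{document}
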